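# Every nondegenerate unstable minimal hypersurface can be doubled

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed, two-sided, nondegenerate minimal hypersurface is a limit of embedded minimal doublings if and only if it is unstable. This holds in every dimension, for every Morse index, and for every large number of necks, without symmetry or genericity assumptions. Jacobi fields induced by Killing fields are allowed, and an example shows that some hypothesis on Jacobi fields is necessary. We also determine the size and distribution of the necks.

## 1. Introduction

Throughout, $\Sigma^n$, $n\ge2$, is a closed, connected, embedded, two-sided minimal hypersurface in a smooth Riemannian manifold $(N^{n+1},g)$. Its Jacobi operator is
$$L=\Delta+V,\qquad V=|A|^2+\operatorname{Ric}(\nu,\nu).$$
Put $\mathcal J=\ker L$. We call $\Sigma$ *nondegenerate* if $\mathcal J=0$, and *unstable* if $L\phi_1=\kappa_1\phi_1$ for some $\phi_1>0$ and $\kappa_1>0$.

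Following [KM], a *doubling with $k$ necks* is a closed embedded hypersurface made of two graphs over the complement of $k$ disjoint balls in $\Sigma$, joined along the boundary with vertical tangent planes. It is diffeomorphic to the double of that complement.

### Previous results

Doublings were first constructed for highly symmetric surfaces, by gluing [KY, K] and later by eigenvalue optimization [KKMS]. Kapouleas and McGrath [KM] reduced the problem for nondegenerate surfaces to finding suitable families of singular solutions of $L\varphi=0$. They found such families under $O(2)\times\mathbb Z_2$ symmetry. They proposed a general doubling theorem: without any symmetry, a surface with $V>0$ should have infinitely many minimal doublings.

The best result without symmetry is due to Chu and Stern [CS]. For a generic metric on a closed 3-manifold, they double every two-sided minimal surface of index one, along some sequence of neck numbers. They raise higher index and higher dimension as further problems.

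For $n\ge3$, Kapouleas and Zou [KZ] doubled the equator of $S^4$ and the spherical self-shrinker in $\mathbb R^4$, using large symmetry groups. A construction of Kapouleas for equators of all dimensions is announced there. Equivariant min-max gives infinitely many topological types of minimal hypersurfaces in $S^{n+1}$ for $n+1\le7$ [Ko]; see also [W].

### Results

Let $\omega=|S^{n-1}|$ and $c_2=\pi$. For $n\ge3$, let $T=\int_1^\infty(r^{2n-2}-1)^{-1/2}dr$ and $c_n=(n-2)\omega T/n$.

**Theorem A.** *Suppose that $\Sigma$ is unstable, and that every element of $\mathcal J$ is the normal component of a Killing field defined near $\Sigma$. Then for every sufficiently large $k$ there is an embedded minimal doubling $M_k$ with exactly $k$ necks, and $M_k\to2\Sigma$ as varifolds. There are points $p_1,\dots,p_k\in\Sigma$ and a number $t=t(k)\to0$ with the following properties.*

1. *The $p_i$ have mutual distances at least $ck^{-1/n}$. After dilation by $1/t$ about any $p_i$, the hypersurfaces $M_k$ converge smoothly on compact sets to the catenoid of waist radius one.*
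2. *$|M_k|=2|\Sigma|-(c_n+o(1))\,k\,t^n$.*
3. *There is a unique positive $w_*\in\bigcap_{p<\infty}W^{2,p}(\Sigma)$ with $\max w_*=1$, $Lw_*\ge0$, and $Lw_*=0$ on $\{w_*<1\}$. Put $\Sigma_*=\{w_*=1\}$ and $\beta_*=\int_{\Sigma_*}V$. Then $\beta_*>0$ and*
$$\frac1k\sum_i\delta_{p_i}\rightharpoonup\frac{V1_{\Sigma_*}}{\beta_*}\,d\mathrm{vol},\qquad kt^{n-2}\to\frac{T\beta_*}{\omega}\ \ (n\ge3),\qquad\frac{|\log t|}{k}\to\frac{2\pi}{\beta_*}\ \ (n=2).$$
*If $V\ge0$, then $\Sigma_*=\Sigma$.*

Since $V>0$ implies instability, this proves the theorem proposed in [KM] under the nondegeneracy hypothesis of their reduction. The hypothesis on Jacobi fields cannot be dropped.

**Theorem B.** *For every $n\ge2$ there are metrics on $S^{n+1}$, arbitrarily close to the round one, with the following property. The equator is totally geodesic and has $V\equiv n$, but no sequence of other closed embedded minimal hypersurfaces converges to it as varifolds with any finite multiplicity.*

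**Corollary C.**

1. *A nondegenerate $\Sigma$ admits minimal doublings converging to $2\Sigma$ if and only if it is unstable.*
2. *For every $n\ge2$ and every large $j$, the round $S^{n+1}$ contains an embedded minimal hypersurface diffeomorphic to $\#_j(S^1\times S^{n-1})$, with area less than $2|S^n|$ and finite symmetry group.*
3. *For every $n\ge2$ and every large $j$, $\mathbb R^{n+1}$ contains a closed embedded self-shrinker diffeomorphic to $\#_j(S^1\times S^{n-1})$.*
4. *Every closed manifold of dimension $3\le n+1\le7$ with a bumpy metric contains connected embedded minimal hypersurfaces with bounded area and unbounded first Betti number.*

Part 2 answers, for all spheres, Yau's question [Y, Problem 32] on constructing minimal hypersurfaces of finite topology without continuous symmetries. The case of $S^4$ is in [KZ].

### Method

For each well-separated configuration of points we construct a hypersurface that is critical for area subject to constraints fixing its necks. We then maximize its exact area over the configuration. This avoids any nondegeneracy requirement on the configuration. The difficulty is to show that the maximum is interior when the number of points tends to infinity. We do so with a sharp estimate of the force on a single neck.

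The ansatz is a smoothed form of linearized doubling [K, KM]. The electrostatic viewpoint, and the idea of seeking the doubling of largest area, come from [CS]. Variational reduction with many bubbles is familiar from semilinear equations [LNW]. The separation argument adapts one of Lieb for Coulomb gases; see [LRY].

## 2. A model problem

### Notation

We use Fermi coordinates on a tube $\Sigma\times(-z_0,z_0)$. Near a point of $\Sigma$, $x$ denotes normal coordinates on $\Sigma$, $r=|x|$, and $\Delta_0$ is the Euclidean Laplacian in $x$. In the coordinates $(x,z)$ we have $g=g_{\rm Euc}+O(r^2+|z|)$ and $\partial_xg=O(r+|z|)$. Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and write $\chi_\rho=\chi(r/\rho)$.

Let $\Gamma(r)=\log r$ if $n=2$, and $\Gamma(r)=-r^{2-n}/(n-2)$ if $n\ge3$. The catenoid $K_t=tK$ of waist $t$ is $\{|z|=h_t(r)\}$, where $h_t(t)=0$ and $h_t'=((r/t)^{2n-2}-1)^{-1/2}$. For $r\ge2t$,
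$$h_t=a(t)+t^{n-1}\Gamma(r)+E_t(r),\qquad E_t=O\big(t(t/r)^{3n-4}\big).$$
Here $a(t)=Tt$ if $n\ge3$ and $a(t)=t\log(2/t)$ if $n=2$. The bound on $E_t$ persists under $r\partial_r$ and $t\partial_t$.

All statements are for large $k$. Set $d=k^{-1/n}$ and
$$s=k^{-1/(n-1)},\ \ \ell=\log k\quad(n\ge3),\qquad\quad s=e^{-k^{1/3}},\ \ \ell=k\quad(n=2).$$
Put $\vartheta=|\Gamma(s)|/k$. Then $\vartheta=o(d)$, and $\ell^Cs=o(d)$ for every $C$. We write $A\approx B$ if $A/B$ is bounded above and below by positive constants.

Fix a smooth radial probability density $\mu^1$ supported in the unit ball. Let
$$\mu^s=s^{-n}\mu^1(\cdot/s),\qquad\Gamma_s=\Gamma*\mu^s,\qquad\gamma=\int\Gamma_s\mu^s\,dx.$$
Thus $\Delta_0\Gamma_s=\omega\mu^s$, and $\Gamma_s=\Gamma$ for $r\ge s$. Let $\mu_p$ be the density on $\Sigma$ of $(\exp_p)_*(\mu^sdx)$, and write $\langle\mu_p,u\rangle=\int\mu_pu$.

The smoothed end $a(t)+t^{n-1}\Gamma_s$ has average height $\bar a(t)=a(t)+\gamma t^{n-1}$. For a small constant $c_*$, we have $\bar a'\ge c>0$ on $(0,c_*s]$. On the corresponding range of heights define
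$$q(\bar a(t))=t^{n-1},\qquad b(y)=\omega q(y)/y.$$
Since $d\log b/d\log y=(n-1)\bar a/(t\bar a')-1$, we get
$$n-2\le\frac{d\log b}{d\log y}\le C\quad(n\ge3),\qquad b=\frac{2\pi}\Lambda,\quad\frac{d\log b}{d\log y}=\frac1{\Lambda-1}\quad(n=2),\tag{1}$$
where $\Lambda=\gamma+\log(2/t)$. Put $b(0)=0$, extend $b$ by a constant for larger $y$, and keep $q=yb/\omega$. Then $b$ is nondecreasing, $b(2y)\le Cb(y)$, and $k\sup b\to\infty$. Let $\Phi(y)=\omega\int_0^yq$.

### States

A *state* is a pair $(p,w)$, with $p\in\Sigma^k$ and $w>0$ smooth, such that
$$Lw=\omega\sum_iq_i\mu_i,\qquad\mu_i=\mu_{p_i},\quad y_i=\langle\mu_i,w\rangle,\quad q_i=q(y_i).\tag{2}$$
Write $b_i=b(y_i)$, $t_i=q_i^{1/(n-1)}$, $m=\max w$ and $\beta=kb(m)$. Call $p$ *$\epsilon$-separated* if its mutual distances are at least $\epsilon d$. Let $\mathcal S(\epsilon,\bar\beta)$ be the set of $\epsilon$-separated states with $\beta\le\bar\beta$.

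Constants may depend on $\epsilon$ and $\bar\beta$. Those called *universal* depend only on $(\Sigma,N,g)$. Estimates are uniform over states.

Let $G=(1-\Delta)^{-1}$ and $\|f\|_*=\sup G|f|$. Then $\|f\|_{L^1}\le C\|f\|_*$ and $\|\mu_p/k\|_*\le C\vartheta$.

**Lemma 1.** *Let $p$ be $\epsilon$-separated, let $I\subset\{1,\dots,k\}$, and let $r_I$ be the distance to $\{p_j:j\in I\}$. If $|f|\le1+k^{-1}\sum_I\mu_j$, then $u=Gf$ satisfies*
$$|u|\le C,\qquad|\nabla u|\le C+Ck^{-1}(r_I+s)^{1-n},\qquad|u(x)-u(x')|\le C(\operatorname{dist}(x,x')+d).$$
*If $r_I(x)\ge\epsilon d/2$, the oscillation of $\nabla u$ on $B_s(x)$ is at most $C\ell s$.*

*Proof.* The kernel satisfies $0<G\le C(1+|\Gamma(\operatorname{dist})|)$ and $|\nabla^jG|\le C\operatorname{dist}^{2-n-j}$ for $j\ge1$. By these bounds, a bounded density has a bounded potential with bounded, log-Lipschitz gradient.

In the same estimates, a term $\mu_j/k$ with $\operatorname{dist}(x,p_j)\ge\epsilon d/4$ may be replaced by $C1_{B_{\epsilon d/8}(p_j)}$, and these balls are disjoint. At most one term remains. It contributes $C\vartheta$ to $|u|$ and $Ck^{-1}(r_I+s)^{1-n}$ to $|\nabla u|$.

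For the third inequality, integrate along a path that avoids the balls $B_{\epsilon d/4}(p_j)$, except for radial segments at its ends. ∎

**Lemma 2.** (a) *Every state satisfies $m\le C_0\sum q_i$ and $\beta\ge\omega/C_0$, with $C_0$ universal.*

(b) *If $p$ is $\epsilon$-separated, $w\ge0$, and $0\le Lw\le(\bar\beta/k)\sum\langle\mu_i,w\rangle\mu_i$, then $\min w\ge c\max w$.*

*Proof.* (a) Testing (2) with $\phi_1$ gives $\int w\le C\sum q_i$. Since $Lw\ge0$, the local maximum principle gives $m\le C\int w$. Finally, $\omega\sum q_i\le\beta m$.

(b) Normalize $\max w=1$. Lemma 1 applies to $w=G((1+V)w-Lw)$. So along any sequence $k\to\infty$, a subsequence converges uniformly to some $w_\infty\ge0$ with maximum $1$. By separation, we may also assume that $k^{-1}\sum\mu_i$ converges weakly to a bounded density. Hence $0\le Lw_\infty\le Cw_\infty$, and Harnack's inequality gives $w_\infty>0$. ∎

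Put $\tau=\min t_i$. On $\mathcal S(\epsilon,\bar\beta)$, Lemma 2 and (1) give
$$w\approx m,\qquad b_i\approx1/k,\qquad q_i\approx m/k,\qquad t_i\approx\tau.$$
If $n\ge3$, then $m\approx\tau\approx k^{-1/(n-2)}$. If $n=2$, then $|\log\tau|\approx k$ and $m\approx k\tau$. In particular $\tau\ll s$, so (1) applies. By elliptic estimates, $\mathcal S(\epsilon,\bar\beta)$ is compact for each large $k$.

**Lemma 3.** *There are universal $\epsilon_0,\beta_1$ such that $\mathcal S(\epsilon_0,\beta_1)\neq\emptyset$ for all large $k$.*

*Proof.* Choose $k$ points successively, each as far as possible from the preceding ones. They are $\epsilon_0$-separated, and balls $B_i=B_{Cd}(p_i)$ cover $\Sigma$ with bounded overlap. The usual potential estimate and Cauchy–Schwarz give
$$\big|\langle\mu_i,u\rangle-\operatorname{avg}_{B_i}u\big|^2\le C\Big(\int_{B_i}|\nabla u|(r+s)^{1-n}\Big)^2\le C|\Gamma(s)|\int_{B_i}|\nabla u|^2.$$
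With Poincaré's inequality, this yields $\int u^2\le Ck^{-1}\sum\langle\mu_i,u\rangle^2+o(1)\int|\nabla u|^2$. Therefore
$$\int(|\nabla u|^2-Vu^2)\ge\tfrac12\|u\|_{H^1}^2-\frac{C_1}k\sum\langle\mu_i,u\rangle^2.$$
Choose $y_*$ with $kb(y_*)=C_1$. Then $\Phi(y)\ge C_1(y^2-y_*^2)/2k$. For $u\ge0$ it follows that
$$J(u):=\tfrac12\int(|\nabla u|^2-Vu^2)+\sum\Phi(\langle\mu_i,u\rangle)\ge\tfrac14\|u\|^2_{H^1}-\tfrac12C_1y_*^2.$$
Also $J<0$ at small positive multiples of $\phi_1$. So $J$ has a nonzero minimizer $w$ among nonnegative functions, and $\|w\|_{H^1}\le Cy_*$.

By $W^{2,p}$ regularity for the obstacle problem [KS], $Lw=1_{\{w>0\}}\,\omega\sum q(y_i)\mu_i$. Thus $Lw\ge0$, so $m\le Cy_*$ and $kb(m)\le\beta_1$. Lemma 2(b) now gives $w>0$. ∎

For $\hat b\in\mathbb R^k$, let $P_{\hat b}u=-Lu+\sum\hat b_i\langle\mu_i,u\rangle\mu_i$. Equation (2) says $P_bw=0$.

**Lemma 4.** *For a state in $\mathcal S(\epsilon,\bar\beta)$:*

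(a) *if $\int uw=0$, then $\|u\|_\infty\le C\|P_bu\|_*$;*

(b) *if $0<\kappa\le1$ and $(1+\kappa)b_i\le\hat b_i\le C/k$ for all $i$, then $\|u\|_\infty\le C\kappa^{-1}\|P_{\hat b}u\|_*$.*

*Proof.* Write $u=wv$. Integration by parts gives
$$\int uP_bu=\int w^2|\nabla v|^2-\sum_ib_iy_i\min_{c\in\mathbb R}\langle\mu_i,w(v-c)^2\rangle.$$
By Poincaré's inequality on $B_s(p_i)$, the sum is at most $Ck^{-1}s^{2-n}m^2\int|\nabla v|^2$. Since $k^{-1}s^{2-n}\to0$,
$$\int uP_bu\ge cm^2\int|\nabla v|^2.$$
In case (a), the right side is at least $c\|u\|_{L^2}^2$.

In case (b), passing to $P_{\hat b}$ adds at least $c\kappa m^2(\int v\bar\mu)^2$, where $\bar\mu=k^{-1}\sum w\mu_i/y_i$. This is a probability density, bounded in $H^{-1}$ by Lemma 1. Hence $\int uP_{\hat b}u\ge c\kappa\|u\|^2_{L^2}$.

Take $\hat b=b$ and $\kappa=1$ in case (a), and put $f=P_{\hat b}u$. In both cases, $\kappa\|u\|_{L^2}^2\le C\|u\|_\infty\|f\|_*$. Moreover,
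$$u=Gf+G\Big((1+V)u-\sum\hat b_i\langle\mu_i,u\rangle\mu_i\Big).$$
By Lemma 1, the last term oscillates by at most $\|u\|_\infty/2$ on balls of a small fixed radius. So $\|u\|_\infty\le C(\|f\|_*+\|u\|_{L^2})$, and the lemma follows. ∎

The linearization of (2) is $-P$, where $P=P_{\hat b}$ with $\hat b_i=\omega\frac{dq}{dy}(y_i)$. By (1) we may take $\kappa=c/\ell$, so
$$\|u\|_\infty\le C\ell\|Pu\|_*.\tag{3}$$
Thus, near each element of $\mathcal S(\epsilon,\bar\beta)$, the states are smoothly parametrized by $p$. Derivatives in $p_i$ refer to this parametrization.

### Moving one point

Let $\psi_p=\chi_\iota\Gamma_s$, centered at $p$, where $\iota$ is a small fixed radius. Put $U_i=w-q_i\psi_{p_i}$. Since $|\psi_p|+|\Delta\psi_p-\omega\mu_p|\le C|\Gamma(s)|$, we have pointwise
$$U_i=w+O(m\vartheta),\qquad(1-\Delta)U_i=(1+V)w-\omega\sum_{j\ne i}q_j\mu_j+O(m\vartheta).\tag{4}$$
By Lemma 1, $|\nabla U_i|\le Cm$ at distance at least $\epsilon d/2$ from the other points. Using normal coordinates at $p_i$, define the covector $F_i=\int dw\,\mu^s\,dx$. By symmetry, $F_i=\int dU_i\,\mu^s\,dx$.

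**Lemma 5.** *Let $(p,w),(p',w')\in\mathcal S(\epsilon,\bar\beta)$ with $p_j'=p_j$ for $j\ge2$. Let $U=U_1$ belong to the first state. Then $m'\approx m$ and $\beta'=(1+o(1))\beta$. Moreover, for some $\sigma\approx1$,*
$$\sum_j(t'_j)^n=\sigma^2(1+o(d))\sum_jt_j^n,\qquad q_1'F_1'=\sigma^2\,q(U)\,dU\big|_{p_1'}+o(d)\frac{m^2}k.$$

*Proof.* We first find $\sigma\approx1$, equal to $1$ if $n\ge3$, with
$$\|w'/\sigma-w\|_\infty\le Cm\vartheta.\tag{5}$$

Suppose $n\ge3$. Then $m'\approx m$ already. For $j\ge2$, let $\hat b_j$ be the difference quotient of $\omega q$ between $y_j$ and $y_j'$, and let $\hat b_1=2b_1$. By (1), $q(y)/y^2$ is nondecreasing, so $\hat b_j\ge(1+y_j'/y_j)b_j$ for $j\geq 2$. The function $P_{\hat b}(w'-w)$ is a combination of $\mu_1$ and $\mu_1'$ with coefficients $O(m/k)$. Lemma 4(b) gives (5).

Suppose $n=2$. The identity $\int wLw'=\int w'Lw$ gives
$$\Big|\sum_{j\ge2}(b_j'-b_j)y_jy_j'\Big|\le Cmm'/k.$$
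By (1), $b_j'-b_j$ is $\log(y_j'/y_j)$ times a positive factor comparable to $k^{-2}$. Since $\log(y_j'/y_j)=\log(m'/m)+O(1)$, we conclude that $m'\approx m$ and $|b_j'-b_j|\le Ck^{-2}$. Hence $\|P_bw'\|_*\le Cm\vartheta$. Take $\sigma=\int ww'/\int w^2$ and apply Lemma 4(a) to get (5).

Now (1), (4) and (5) give $\beta'=(1+o(1))\beta$ and
$$q_j'=\sigma q_j(1+O(\vartheta))\quad(j\ge2),\qquad q_1'=\sigma q(U(p_1'))(1+O(\vartheta)).$$
The formula for $\sum(t_j')^n$ follows, since its first term has relative size $O(1/k)=o(d)$.

Subtracting the two versions of (4) gives
$$|(1-\Delta)(U_1'/\sigma-U)|\le Cm\vartheta\Big(1+k^{-1}\sum_{j\ge2}\mu_j\Big).$$
Lemma 1, applied to this difference and to $U$, yields $F_1'=\sigma\,dU|_{p_1'}+O(m\vartheta+m\ell s)$. ∎

## 3. Proof of Theorem A

Sections 4 and 5 prove the following statement.

**Proposition 6.** *Fix $\epsilon,\bar\beta$. For large $k$, each state in $\mathcal S(\epsilon,\bar\beta)$ determines an embedded doubling $M$ with $k$ necks, depending smoothly on the state, with these properties.*

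(a) *$M\to2\Sigma$ as $k\to\infty$, and the dilation of $M$ by $1/t_i$ about $p_i$ converges smoothly on compact sets to $K$.*

(b) *$\mathcal D:=2|\Sigma|-|M|=c_n(1+o(d))\sum t_i^n$.*

(c) *$\partial_{p_i}|M|=2\omega q_iF_i+o(d)\,m^2/k$.*

(d) *If $\partial_{p_i}|M|=0$ for all $i$, then $M$ is minimal.*

Steps 1 and 3 below produce universal constants $\beta_2$ and $r_0$. Set
$$\epsilon=\min(\epsilon_0,r_0/4),\qquad\bar\beta=2\max(\beta_1,\beta_2).$$
Apply Proposition 6 on $\mathcal S(\epsilon/4,2\bar\beta)$. Let $(p,w)$ minimize $\mathcal D$ on the nonempty compact set $\mathcal S(\epsilon,\bar\beta)$.

**Step 1: the bound on $\beta$ is not attained.** Define $t_0$ by $kb(\bar a(t_0))=\beta_1$. The state of Lemma 3 has all waists at most $t_0$. By (b), the minimizer satisfies $\sum t_i^n\le2kt_0^n$. Hölder's inequality and Lemma 2(a) give
$$m\le2C_0kt_0^{n-1}=2C_0\beta_1\bar a(t_0)/\omega.$$
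Since $b(2y)\le Cb(y)$, we get $\beta\le\beta_2$ with $\beta_2$ universal.

**Step 2: a variational inequality.** Let $U=U_1$ and $r_j=\operatorname{dist}(\cdot,p_j)$. We claim that
$$U(x)-U(p_1)\le o(d)\,m\operatorname{dist}(x,p_1)\quad\text{if }r_j(x)\ge\epsilon d\text{ for all }j\ge2.\tag{6}$$
Join $p_1$ to $x$ by a unit-speed path of length at most $C\operatorname{dist}(x,p_1)$ that avoids the disjoint balls $B_{\epsilon d/3}(p_j)$, $j\ge2$. Move the first point along it.

By (3) and compactness, this motion lifts to a path of states as long as $\beta'<2\bar\beta$. Lemma 5 and Step 1 keep $\beta'<\bar\beta$. So the whole path lifts, and it ends in $\mathcal S(\epsilon,\bar\beta)$.

Apply (b), (c) and Lemma 5 along the path, with parameter $l$. The factors $\sigma^2$ cancel, and $|q(U)\,dU|\le Cm^2/k$. Thus
$$\mathcal D\,\frac{d}{dl}\log\mathcal D'=-2\frac d{dl}\Phi(U(p_1'))+o(d)\frac{m^2}k.$$
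At the endpoint $\mathcal D'\ge\mathcal D$. Integrating and using $\Phi'(U)\approx m/k$ proves (6).

**Step 3: the bound on separation is not attained.** Put $R=r_0d$ and
$$\Theta(r)=\Gamma(R)-\Gamma_s(r)+\frac{r^2-R^2}{2R^n}\quad(r\le R),\qquad\Theta(r)=0\quad(r\ge R).$$
Then $0\le\Theta\le C|\Gamma(s)|$, and $\Theta\ge cR^{2-n}$ on $[0,R/2]$. Where $r_j<R$,
$$\Delta\Theta(r_j)=-\omega\mu_j+nR^{-n}+o(k).$$
Embed $\Sigma$ smoothly in a Euclidean space with diameter at most $1$. Fix $\eta\in(0,1/4]$, and let $x^*$ maximize
$$U(x)+\sum_{j\ge2}q_j\Theta(r_j(x))-\eta m|x-p_1|^2.\tag{7}$$
The first two terms equal $w+O(m\vartheta)$, so $w(x^*)\ge(1-\eta-o(1))m$.

Let $I=\{j\ge2:r_j(x^*)<R\}$. For $j\in I$, Lemma 1 gives $y_j\ge m/2$. Hence $q_j\ge q(m/2)\ge c_1m/k$, where $c_1$ is universal by Lemma 2(a).

The terms of (7) with $j\notin I$ are nonnegative and vanish at $x^*$. After dropping them, $x^*$ is still a maximum, and the function is smooth near $x^*$. Taking the Laplacian and using (4) gives
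$$0\ge-C_2m+\sum_{j\in I}q_j\,k\,(nr_0^{-n}-o(1)),$$
with $C_2$ universal. Choose $r_0$ so that $c_1nr_0^{-n}>2C_2$. Then $I=\emptyset$, and (6) applies to $x^*$. Comparing (7) at $x^*$ and $p_1$, we obtain
$$\sum_{j\ge2}q_j\Theta(r_j(p_1))\le o(d)\,m|x^*-p_1|-\eta m|x^*-p_1|^2\le o(d^2)\,m.$$
A point $p_j$ within distance $R/2$ of $p_1$ would contribute at least $cmd^2$. So there is no such point. The same argument applies to every $p_i$, and the configuration is $r_0/2$-separated.

By Steps 1 and 3, the minimizer is an interior critical point. By (d), $M_k=M$ is minimal.

**Step 4: asymptotics.** By (6), $w(p_1)\ge w(x^*)-o(m)\ge(1-\eta-o(1))m$. Since $\eta$ is arbitrary, $y_i=(1+o(1))m$ uniformly in $i$. So $t_i=(1+o(1))t$, where $\bar a(t)=m$. This proves parts 1 and 2 of the theorem.

Along a subsequence, $w/m\to w_*>0$ uniformly, $\beta\to\beta_\infty>0$, and $k^{-1}\sum\delta_{p_i}$ converges to a bounded density $\rho$ supported in $\{w_*=1\}$. Equation (2) gives $Lw_*=\beta_\infty\rho$. Thus $w_*$ has the stated properties. Since $\Delta w_*=0$ almost everywhere on $\Sigma_*$, we get $\beta_\infty\rho=V1_{\Sigma_*}$ and $\beta_\infty=\beta_*$. The asymptotics of $t$ follow from $\beta=k\omega t^{n-1}/\bar a(t)$.

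For uniqueness, let $w_1,w_2$ be two such functions. As in [BO],
$$\int(w_1^2-w_2^2)\Big(\frac{Lw_1}{w_1}-\frac{Lw_2}{w_2}\Big)=-\int(w_1^2+w_2^2)\Big|\nabla\log\frac{w_1}{w_2}\Big|^2.$$
The left side is nonnegative, because $Lw_j\ge0$ is supported where $w_j=1$. So $w_1=w_2$, and the whole sequence converges. If $V\ge0$, the solution is $w_*=1$. ∎

## 4. Construction of the hypersurfaces

Fix a state in $\mathcal S(\epsilon,\bar\beta)$. Write $A\preceq B$, or $A=\tilde O(B)$, if $|A|\le C\ell^CB$. Call a quantity *negligible* if it is $o(\ell^{-C})$ for every $C$. In all dimensions, $s/d$ and $\tau/s$ are negligible, and
$$m\preceq\tau,\quad|\log\tau|\le C\ell,\quad c\le k\tau^{n-2}\preceq1,\quad s^{n-1}\le C\tau^{n-2},\quad(\tau/s)^{2n-2}\le C\tau.\tag{8}$$

### Norms

Now $r$ is the distance to the nearest $p_i$. Put
$$\delta=\epsilon d/4,\qquad\varrho=\min(\max(r,\tau),\delta),\qquad W=\tau^{n-2}\varrho^{-n},\qquad W_1=1+\varrho W.$$
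We will repeatedly use
$$1\le W_1^2\le CW,\qquad\varrho W_1\le C,\qquad\int_{B_\delta(p_i)}W\preceq\tau^{n-2},\qquad\int_\Sigma W\preceq1.\tag{9}$$
Also $(\tau W_1)^2\le C\tau$ where $r\ge s$, and $1/W$ is negligible where $r\le6s$.

With $B=B_{\varrho(x)/10}(x)$, define the weighted Hölder norms
$$\|f\|_Y=\sup_x\frac{\sup_B|f|+\varrho(x)^{1/2}[f]_{1/2,B}}{W(x)},\qquad\|u\|_X=\sup|u|+\sup\frac{|\nabla u|}{W_1}+\|\nabla^2u\|_Y.$$

**Lemma 7.** *On $\Sigma$, we have $\|f\|_*\preceq\|f\|_Y$ and $\|u\|_X\preceq\|Lu\|_Y+\|u\|_\infty$.*

*Proof.* A ball of radius $R$ meets at most $C(1+kR^n)$ of the balls $B_\delta(p_i)$, and $W\preceq1$ outside them. So $\int_{B_R}W\preceq\tau^{n-2}+R^n$.

Let $\|f\|_Y\le1$, and split $f$ by a cutoff supported in $B_{\varrho(x)/2}(x)$. Schauder estimates at scale $\varrho(x)$ control the potential of the near part. For the far part, sum over the $O(\ell)$ dyadic radii $R\ge c\varrho(x)$. The $j$th derivative of its potential is
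$$\preceq\sum_RR^{2-n-j}(\tau^{n-2}+R^n).$$
For $j=0,1,2,3$, this is $\preceq1,\ W_1,\ W,\ W/\varrho$ respectively. Hence $\|f\|_*+\|Gf\|_X\preceq1$.

Finally, write $u=-GLu+G((1+V)u)$. The last term has $C^1$ norm at most $C\|u\|_\infty$. This controls $\nabla u$, hence $\|(1+V)u\|_Y$, and hence $\|u\|_X$. ∎

### The approximate hypersurface

Equation (2) and Lemma 7 give $\|w\|_X\preceq\tau$. Work near $p_i$ and drop the index. Put
$$v=w-a(t)-q\Gamma_s=U_i-a(t).$$
Then $\langle\mu_i,v\rangle=0$ and $|\nabla v|\le Cm$. On $B_{8s}$, the function $Lv=-Va(t)-q(L\Gamma_s-\omega\mu_i)$ has $j$th derivatives $O(ms^{-j})$. Interior estimates give $|\nabla^jv|\le C_jms^{1-j}$ on $B_{6s}$.

For $t\le r\le6s$ define
$$\varphi=h_t+\tilde v,\qquad\tilde v=(1-\chi_{4t})v-(1-\chi_s)E_t.$$
This equals $w$ for $r\ge2s$, and we extend it by $w$. By (8),
$$|\nabla^j\tilde v|\preceq\tau s\,r^{-j},\qquad\text{and}\qquad|\nabla\tilde v|\preceq\tau\ \text{ for }r\ge8t.\tag{10}$$
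For $r\ge2t$, we have $c\tau\le\varphi\le Cm$, $|\nabla\varphi|\le C$ and $\|\varphi\|_X\preceq\tau$.

Let $M_0$ be the union of the graphs of $\pm\varphi$ over $\Sigma\setminus\bigcup B_{t_i}(p_i)$. Its *cores*, where $r\le4t$, are pieces of $K_t$. Its *sheets* are the parts where $r\ge3t$. We use the norms $X,Y$ on $M_0$, with the metric of $\Sigma$ on the sheets and that of $K_t$ on the cores.

Choose a transversal vector field $\xi$ on $K$ that is invariant under $O(n)$ and under $z\mapsto-z$, and equals $\pm\partial_z$ on the two ends for $r\ge2$. Transfer it to $M_0$. For small $u$, let $M_u$ be obtained by displacing $M_0$ by $u\xi$ in our coordinates. Its sheets are the graphs of $\pm(\varphi+u_\pm)$.

Let $\Omega_u$ be the region between the two sheets, and $\nu$ its outward normal. Put $\mathcal N(u)=-\operatorname{div}_{M_u}\nu$ and $\mathcal L=D\mathcal N(0)$. Let
$$\mathcal Ku=(\Delta_{K_t}+|A|^2)(\langle\xi,\nu\rangle u)$$
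be the corresponding Euclidean operator on $K_t$. For $r\le5s$, we identify $M_0$ with $K_t$ by vertical projection.

**Lemma 8.** *We have $\|\mathcal N(0)\|_Y\preceq\tau s$, and $\|D^2\mathcal N(u)\|\preceq1/\tau$ for $\|u\|_X\le\tau\sqrt s$. As maps $X\to Y$, the operators $\mathcal L-L$ on $\{r\ge s\}$ and $\mathcal L-\mathcal K$ on $\{r\le5s\}$ have negligible norm.*

*Proof.* On a core, dilate by $1/t$. The hypersurface becomes a fixed piece of $K$, and the metric is Euclidean up to $O(\tau)$ in every $C^j$. Since $W\approx\tau^{-2}$ there, all claims follow.

On the sheets, put $\phi=\varphi+u_\pm$. Comparison with the product metric gives
$$\mathcal N(u)=L\phi+Q(\phi)+R_\pm(\phi),\qquad Q(\phi)=\operatorname{div}\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^2}}-\Delta\phi.$$
Here $Q$ is linear in $\nabla^2\phi$ with coefficients $O(|\nabla\phi|^2)$. Also $R_\pm=\phi R_1\cdot\nabla^2\phi+R_2$, where $R_1,R_2$ are smooth in $(x,\phi,\nabla\phi)$ and $R_2$ vanishes to second order at $(\phi,\nabla\phi)=0$.

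We display pointwise bounds. The Hölder seminorms obey the same bounds, because those of each factor do. From $\|\phi\|_X\preceq\tau$, $|\nabla\phi|\le C$ and (9),
$$\|D^jR_\pm\|\preceq\tau^{2-j}\quad(j=0,1,2),\qquad\|D^2Q\|\preceq1/\tau,$$
$$|Q(\phi)|\preceq\tau(\tau W_1)^2W,\qquad|DQ(\phi)u|\preceq(\tau W_1)^2W\|u\|_X.$$
This proves the bounds on $D^2\mathcal N$ and $\mathcal L-L$. For $r\ge s$ we have $L\varphi=L(\chi_sE_t)=O(\tau^2W)$, so the bound on $\mathcal N(0)$ holds there too.

For $3t\le r\le s$, write $\varphi=w+(h_t-a-q\Gamma_s)-\chi_{4t}v$. Radial functions satisfy $L\psi=\Delta_0\psi+O(r|\psi'|+|\psi|)$, and $qr^{2-n}\le C\tau s^2W$. So
$$L\varphi=\Delta_0h_t+\tilde O(\tau sW).$$
By (10),
$$|Q(\varphi)-Q(h_t)|\le C|\nabla\varphi|^2|\nabla^2\tilde v|+C|\nabla\tilde v||\nabla^2h_t|\preceq\tau sW.$$
Let $Q_0$ be the Euclidean version of $Q$. Then $Q(h_t)=Q_0(h_t)+O(rh_t')$ and $\Delta_0h_t+Q_0(h_t)=0$. This completes the bound on $\mathcal N(0)$.

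Finally, $\mathcal K=\Delta_0+DQ_0(h_t)$ on the sheets. For $r\le5s$,
$$|(L-\Delta_0)u|\le C(s^2W+sW_1+1)\|u\|_X,$$
and (9), (10) give $|(DQ(\varphi)-DQ_0(h_t))u|\preceq sW\|u\|_X$. Both are negligible multiples of $W\|u\|_X$. ∎

### The constrained problem

In the coordinates at $p_i$, define the vector-valued function $Z_i=\chi_s\,x/r^{n+2}$, independent of $z$. Its singular axis does not meet $\overline{\Omega_u}$. It depends on the state only through $p_i$.

Let $\mathcal H$ be the space of ambient functions
$$H=\tau^{n-1}\sum_i\lambda_i\cdot Z_i+m^{-1}z\,e(x),\qquad\lambda_i\in\mathbb R^n,\quad e\in\mathcal J,$$
with norm $\max|\lambda_i|+\|e\|_\infty$. We solve the following system for $(u,H)\in X\times\mathcal H$:
$$\mathcal N(u)=H|_{M_u},\qquad\tau\int_{\Omega_u}Z_i=0\ \ (1\le i\le k),\qquad m^{-1}\int_{\Omega_u}ze'=0\ \ (e'\in\mathcal J).\tag{11}$$
Write it as $\mathcal F(u,H)=0$. On the target, use the $Y$ norm plus the maximum of the constraint values over $i$ and $\|e'\|_\infty\le1$.

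At $u=0$, the constraints would vanish by symmetry if $\tilde v=0$ and the volume form were Euclidean (for $Z_i$) or even in $z$ (for $ze'$). Their values are therefore bounded by
$$C\tau\int_{t\le r\le2s}r^{-n-1}\big(|\tilde v|+m(r^2+m)\big)+Cm^2\preceq\tau s.$$
The second derivatives of the constraints and of $H|_{M_u}$ are $\preceq1/\tau$. This follows by scaling on the cores and by differentiating in $z$ on the sheets. With Lemma 8, we get
$$\|\mathcal F(0)\|\preceq\tau s,\qquad\|D^2\mathcal F\|\preceq1/\tau\ \text{ on the ball of radius }\tau\sqrt s.\tag{12}$$

To invert $D\mathcal F(0)$, we first need an estimate on the unit catenoid.

**Lemma 9.** *Let $R$ be large and $Z^R=\chi(5r/R)\,x/r^{n+2}$. Suppose that $u$, defined on $K\cap\{r\le R\}$, has mean zero on every $O(n)$-orbit. Then for $\lambda\in\mathbb R^n$,*
$$|\lambda|+\sup r^{-1/2}|u|\le C\Big(\sup r^{3/2}|\mathcal Ku-\lambda\cdot Z^R|+\Big|\int_KZ^R\langle\xi,\nu\rangle u\Big|+R^{-1/2}\sup_{r\ge R/2}|u|\Big).$$

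*Proof.* Otherwise there is a sequence with $R\to\infty$, left side equal to $1$, and bracket tending to $0$. A subsequence of $\langle\xi,\nu\rangle u$ converges locally to $\phi=O(r^{1/2})$, with
$$(\Delta_K+|A|^2)\phi=r^{-n-2}\lambda\cdot x,\qquad\int_Kr^{-n-2}x\,\phi=0.$$
Pair the equation with the translational Jacobi field $r^{-n}\lambda\cdot x$. The boundary terms are $O(r^{-1/2})$, so the limit $\lambda$ is zero.

On each end, the Jacobi equation in spherical harmonics of degree $j\ge1$ has solutions asymptotic to $r^j$ and $r^{2-n-j}$. Our growth bound selects the second. For $j=1$ the solution is a multiple of $r^{1-n}$, and the integral condition makes it zero. For $j\ge2$, the maximum principle applied to its quotient by $r^{1-n}$ makes it zero. Hence $\phi=0$.

The supremum on the left is therefore attained at radii tending to infinity and at most $R/2$. Rescale by these radii. A limit is a nonzero harmonic function, bounded by $|x|^{1/2}$. It is defined on $\mathbb R^n\setminus\{0\}$, or on a punctured ball near whose boundary it vanishes. The singularity is removable, so Liouville's theorem or the maximum principle gives a contradiction. ∎

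**Lemma 10.** *$D\mathcal F(0)$ is invertible, and $\|D\mathcal F(0)^{-1}\|\preceq1$.*

*Proof.* The operator is Fredholm of index zero, so an a priori estimate suffices. Fix $(u,H)$. Let $\theta$ denote any quantity bounded by $C\ell^C\|D\mathcal F(0)(u,H)\|$ plus a negligible multiple of $\|(u,H)\|$. Write $O_Y(\theta)$ for a function of $Y$ norm at most $\theta$. We must show $\|(u,H)\|\le\theta$.

*Step 1: one neck.* For $r\le5s$, the term $m^{-1}ze$ is $O_Y(\theta)$, because $1/W$ is negligible. Lemma 8 and the linearized constraint give
$$\mathcal Ku=\tau^{n-1}\lambda\cdot Z+O_Y(\theta),\qquad\Big|\tau\int_{K_t}Z\langle\xi,\nu\rangle u\Big|\le\theta.$$
Write $u=\bar u+u^\perp$, where $\bar u$ is the $O(n)$-average. Lemma 9, with $R=5s/t$, gives $|\lambda|\le\theta$ and $|u^\perp|\le\theta(r/t)^{1/2}$. Its boundary term is absorbed in $\theta$, since $t/s$ is negligible.

The invariant solutions of $\mathcal KJ=0$ are spanned by $J_1$ and $J_2$, which come from dilation and vertical translation. On the sheets, $J_1=\partial_th_t$ and $J_2=\pm1$. Write
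$$\bar u=\alpha J_1+\zeta J_2+u^0,$$
with $u^0$ vanishing to first order at the waist. Then $|\alpha|+|\zeta|\le C\|u\|_X$. On the sheets,
$$\mathcal Ku^0=r^{1-n}\partial_r\big(r^{n-1}(1+h_t'^2)^{-3/2}\partial_ru^0\big).$$
Integrating the ODE from the waist gives $|u^0|\le\theta$.

Put $u^\sharp=u^0+u^\perp$. Then $\mathcal Ku^\sharp=O_Y(\theta)$. By Schauder estimates, the scale-invariant $C^{2,1/2}$ norm of $u^\sharp$ at radius $r\le4s$ is at most $\theta(r/t)^{1/2}$. The scale-invariant coefficients of $\mathcal K-\Delta_0$ are $O((t/r)^{2n-2})$. Therefore
$$\Delta_0\big((1-\chi_{4t})u^\sharp_\pm\big)=O_Y(\theta).\tag{13}$$

*Step 2: transfer to $\Sigma$.* On each $B_{4s}(p_i)$, define
$$\hat u_\pm=(1-\chi_{4t})u_\pm^\sharp+\alpha\,\partial_t\big[a(t)+t^{n-1}\Gamma_s+(1-\chi_s)E_t\big]\pm\zeta.$$
This equals $u_\pm$ for $r\ge2s$, and we extend it by $u_\pm$. We have $\|\hat u_\pm\|_X\preceq\|u\|_X$. By (8), (13) and Lemma 8,
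$$L\hat u_\pm=\omega\sum_i(n-1)t_i^{n-2}\alpha_i\mu_i\pm m^{-1}we+O_Y(\theta).$$
Since $u^\perp$ has zero spherical means,
$$\langle\mu_i,\hat u_\pm\rangle=\alpha_i\bar a'(t_i)\pm\zeta_i+O(\theta).$$

*Step 3: the even part.* Note that $\frac{dq}{dy}(y_i)=(n-1)t_i^{n-2}/\bar a'(t_i)$. So $u_{\rm ev}=(\hat u_++\hat u_-)/2$ satisfies $Pu_{\rm ev}=O_Y(\theta)$. By (3) and Lemma 7, $\|u_{\rm ev}\|_\infty\le\theta$. Hence $|\alpha_i|\le\theta$.

*Step 4: the odd part.* The function $u_{\rm od}=(\hat u_+-\hat u_-)/2$ satisfies $Lu_{\rm od}=m^{-1}we+O_Y(\theta)$. Testing with $e$ and using $w\approx m$ gives $\|e\|_\infty\le\theta$.

Put $f=Lu_{\rm od}$. Then $L(u_{\rm od}+Gf)=(1+V)Gf$ is bounded by $\theta$. So $\|u_{\rm od}-e'\|_\infty\le\theta$ for some $e'\in\mathcal J$. The balls $B_{4s}(p_i)$ have negligible total volume. The last linearized constraint in (11) therefore gives
$$\Big|m^{-1}\int we'u_{\rm od}\Big|\le\theta\|e'\|_\infty.$$
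It follows that $\|e'\|_\infty$, $\|u_{\rm od}\|_\infty$ and all $|\zeta_i|$ are at most $\theta$.

Lemma 7 now gives $\|\hat u_\pm\|_X\le\theta$. For $r\ge8t$, the difference $u_\pm-\hat u_\pm$ is $\alpha$ times a function of $X$ norm $\preceq1$. For $r\le10t$, Step 1 controls $u$. Hence $\|(u,H)\|\le\theta$. ∎

By (12), Lemma 10 and the contraction principle, (11) has a unique solution in the ball of radius $\tau\sqrt s$. It satisfies
$$\|u\|_X+\|H\|\preceq\tau s.\tag{14}$$
Set $M=M_u$ and $\Omega=\Omega_u$. The linearization at this solution is invertible, so $M$ depends smoothly on the state. The numbers $\tau$ and $m$ in (11) are only normalizations and may be held fixed locally.

By (10) and (14), the sheets are disjoint and the dilated necks converge to $K$ in $C^2$. Elliptic regularity makes the convergence smooth. The vertical projection of $K$ has a nondegenerate fold along the waist, and this persists. So $M$ is an embedded doubling.

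Outside the balls $B_{2s}(p_i)$, the graphs tend to zero in $C^1$. The rest of $M$ has area $O(ks^n)\to0$. This proves Proposition 6(a).

## 5. The area and its derivative

Since $\Sigma$ is minimal, a graph with small height and bounded slope has area density
$$\sqrt{1+|\nabla\phi|^2}-\tfrac12V\phi^2+\mathcal A(x,\phi,\nabla\phi).\tag{15}$$
Here $\mathcal A$ is smooth, and it and its covariant $x$-derivatives are $O(|\phi|^3+|\phi||\nabla\phi|^2)$.

### Proof of Proposition 6(b)

Along the segment from $0$ to $u$, we have $\|\mathcal N\|_Y\preceq\tau s$. The first variation formula gives
$$|M|-|M_0|\preceq(\tau s)^2\int W\preceq k\tau^ns.$$

Let $\Sigma'=\Sigma\setminus\bigcup B_{2s}(p_i)$. There $Lw=0$ and $|\nabla w|^2\preceq\tau$. By (15), the area of $M_0$ over $\Sigma'$ is
$$2|\Sigma'|-\sum_i\int_{\partial B_{2s}(p_i)}w\,\partial_rw+\tilde O(k\tau^{n+1}).$$
On each boundary sphere,
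$$w=h_t(2s)+\tilde O(\tau s),\qquad\int\partial_rw=\omega q+O(ms^n),\qquad\int|\partial_rw|\preceq\tau^{n-1}.$$
So each boundary integral is $\omega qh_t(2s)+\tilde O(\tau^ns)$.

Over $B_{2s}(p_i)$, compare the excess of the area over $2|B_{2s}(p_i)|$ with the same excess for the Euclidean $K_t$. The core contributes a difference $O(\tau^{n+1})$. By (8)–(10), the rest contributes at most
$$C\int_{4t\le r\le2s}\Big(|\nabla\tilde v|(h_t'+|\nabla\tilde v|)+(r^2+\varphi)|\nabla\varphi|^2+\varphi^2\Big)\preceq\tau^ns.$$

Direct integration gives
$$|K\cap\{r\le R\}|=\frac{2\omega}n\Big(R\sqrt{R^{2n-2}-1}+h_1(R)\Big)=\frac{2\omega}nR^n+\omega h_1(R)-c_n+O(R^{4-3n}).$$
Take $R=2s/t$, rescale, and add the contributions. The terms $\omega qh_t(2s)$ cancel, leaving
$$|M|=2|\Sigma|-c_n\sum t_i^n+\tilde O(k\tau^ns).$$
Since $\ell^Cs=o(d)$, this proves (b). ∎

### Proof of Proposition 6(d)

Move $p_i$ with unit velocity $\mathbf v$, keeping the other points fixed. Extend the initial function $H$ along this family by keeping each $\tau^{n-1}\lambda_j$ parallel and $m^{-1}e$ fixed. Only the term $H_i=\tau^{n-1}\lambda_i\cdot Z_i$ changes. By (11), $\int_\Omega H=0$ along the family. So
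$$\partial_{\mathbf v}|M|=-\int_MH\langle\dot M,\nu\rangle=\int_\Omega\dot H_i.$$

Let $\rho=2s$ if $n\ge3$, and $\rho=\delta/2$ if $n=2$. In both cases,
$$\rho^{n-1}\le C\tau^{n-2},\qquad W_1\preceq1\ \text{ for }r\ge\rho.\tag{16}$$
Let $\Xi=\chi_\rho\,\mathbf v\cdot\partial_x$. The normal coordinates of a fixed point move by $\dot x=-\mathbf v+O(r^2)$. Also $\operatorname{div}_g\Xi=O(r)$ on $\Omega\cap\{r\le2s\}$. Hence
$$\dot H_i=-\operatorname{div}_g(H_i\Xi)+O(\tau^{n-1}|\lambda_i|r^{-n}).$$
The divergence theorem gives
$$\partial_{\mathbf v}|M|=-\int_MH_i\langle\Xi,\nu\rangle+\tilde O(\tau^n|\lambda_i|).\tag{17}$$
On $K$, the horizontal part of $\nu$ is $-x/r^n$. Dilating by $1/t_i$ and using dominated convergence, we find
$$\partial_{\mathbf v}|M|=\frac{\tau^{n-1}}{t_i}\Big(\frac{\lambda_i\cdot\mathbf v}n\int_Kr^{-2n}+o(|\lambda_i|)\Big).$$
At a critical point, all $\lambda_i$ therefore vanish, and $H=m^{-1}ze$.

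Choose a Killing field $\mathbf k$ with normal component $e$ on $\Sigma$, depending linearly on $e$. Its flow preserves area, so
$$0=\int_Mze\langle\mathbf k,\nu\rangle=\int_\Omega\mathbf k(ze)=\int_\Omega\big(e^2+O(|z|)\|e\|_\infty^2\big)\ge(cm-Cm^2)\|e\|^2_\infty.$$
Thus $e=0$, and $M$ is minimal. ∎

### Proof of Proposition 6(c)

We have $|\langle\Xi,\nu\rangle|\preceq\tau W_1$. So (9) and (14) give $\int_Mm^{-1}ze\langle\Xi,\nu\rangle\preceq\tau^ns$. By (17) and the first variation formula,
$$\partial_{\mathbf v}|M|=\int_M\operatorname{div}_M\Xi+\tilde O(\tau^ns).$$
The part $r\le3t$ contributes $O(\tau^{n+1})$, since $\partial_xg=O(\tau)$ there.

Let $\phi=\varphi+u_\pm$. Differentiating (15) along the flow of $\Xi$ shows that each sheet contributes
$$\int_{r\ge3t}\big(\operatorname{div}_\Sigma\Xi+S(\phi)+\mathcal E\big),$$
where
$$S(\phi)=\tfrac12|\nabla\phi|^2\operatorname{div}\Xi-\langle\nabla_{\nabla\phi}\Xi,\nabla\phi\rangle-\tfrac12\phi^2\operatorname{div}(V\Xi),$$
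$$|\mathcal E|\le C|\nabla\Xi||\nabla\phi|^4+C(|\Xi|+|\nabla\Xi|)(|\phi|^3+|\phi||\nabla\phi|^2).$$

We have $|\nabla\Xi|\le Cr$ for $r\le\rho$, and $|\nabla\Xi|\le C/\rho$ for $\rho\le r\le2\rho$. The divergence term integrates to $-\int_{B_{3t}}\operatorname{div}\Xi=O(\tau^{n+1})$. By (9), $\mathcal E\preceq\tau^3W$ for $r\le\rho$. By (16), $\mathcal E\preceq\tau^3/\rho$ on the annulus. So $\int\mathcal E\preceq\tau^{n+1}$.

Next replace $\int_{r\ge3t}S(\phi)$ by $\int_\Sigma S(w)$. There are three regions.

- For $r\le2s$, both integrands are $\preceq\tau^2(sW+1)$.
- For $2s\le r\le\rho$, we have $\phi-w=u_\pm$, and the integrands differ by $\preceq\tau^2sW$.
- For $\rho\le r\le2\rho$, they differ by $\preceq\tau^2s/\rho$.

By (8), (9) and (16), each region contributes $\tilde O(\tau^ns)$. Finally, integration by parts and (2) give
$$\int_\Sigma S(w)=\int_\Sigma\Xi(w)\,Lw=\omega q_iF_i(\mathbf v).$$
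Adding the two sheets yields $\partial_{\mathbf v}|M|=2\omega q_iF_i(\mathbf v)+\tilde O(\tau^ns)$. Since $\tau^n\le Cm^2/k$, this proves (c). Proposition 6 and Theorem A are now proved. ∎

## 6. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** The obstruction is of Kazdan–Warner type. On $S^{n+1}\subset\mathbb R^{n+2}$, put $z=x_{n+2}$. Take the metric $e^{2\psi}g_{\rm round}$ with $\psi=\eta x_1z^3$ and $\eta\ne0$ small. Since $\psi=O(|z|^3)$, the equator $\{z=0\}$ is totally geodesic and has $V=n$.

Let $M$ be a closed minimal hypersurface for this metric. All integrals and derivatives below use the round metric. Varying $\int_Me^{n\psi}$ along the rotation $x_1\partial_z-z\partial_{x_1}$ gives
$$\int_Me^{n\psi}(3x_1^2z^2-z^4)=0.\tag{18}$$
The round mean curvature of $M$ is $O(z^2)$, so $\Delta_Mz^2\ge-Cz^2$. The mean value inequality for submanifolds of bounded mean curvature [MS] gives $\sup_Mz^2\le C\int_Mz^2$, with $C$ independent of $M$.

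Suppose that $M_j$ converges to a multiple of the equator. Then $\sup_{M_j}|z|\to0$. For a small fixed $c>0$ and large $j$, the set $M_j\cap\{|x_1|\le c\}$ has area at most $1/(2C)$. Hence
$$\int_{M_j}x_1^2z^2\ge\frac{c^2}2\int_{M_j}z^2,\qquad\int_{M_j}z^4\le o(1)\int_{M_j}z^2.$$
By (18), $z\equiv0$ on $M_j$ for large $j$. ∎

**Proof of Corollary C.**

1. Theorem A gives one direction. If $\Sigma$ is stable and nondegenerate, the graphs of small multiples of its first eigenfunction foliate a neighborhood. Away from $\Sigma$, their mean curvature vectors point strictly toward it. By the maximum principle, this neighborhood contains no other closed minimal hypersurface. By the monotonicity formula, minimal doublings converging to $2\Sigma$ would eventually lie in it.

2. The equator has $L=\Delta+n$. It is unstable, and its Jacobi fields come from rotations. Apply Theorem A with $k=j+1$.

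   The identity component of the symmetry group preserves each component of $\{|A|\ge1/t\}\subset M_k$. This set meets every neck. Outside the balls $B_{2s}(p_i)$ we have $|A|\preceq1+\tau W=o(1/t)$, so its components have diameter tending to zero. The necks become dense in the equator. For large $k$, the identity component therefore lies in an arbitrarily small neighborhood of the identity in $SO(n+2)$, and so it is trivial.

3. Self-shrinkers are the minimal hypersurfaces of $e^{-|x|^2/2n}g_{\rm Euc}$. The Jacobi operator of $S^n(\sqrt{2n})$ is a positive multiple of $\Delta+1$. The eigenvalues of $-\Delta$ on this sphere are $0,\ \frac12,\ \frac{n+1}n,\dots$. So it is unstable and nondegenerate, and Theorem A applies.

4. A metric is bumpy if all its closed immersed minimal hypersurfaces are nondegenerate. In these dimensions, such a metric has a connected, closed, embedded, two-sided minimal hypersurface $\Sigma$ of index one [MN1, Z]; see [MN2, Proposition 3.1]. Its doublings have $|M_k|<2|\Sigma|$. Removing $k-1$ waists leaves $M_k$ connected, so $b_1(M_k)\ge k-1$. ∎
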